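\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,mathtools,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\B}{\mathbb B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\e}{\mathrm e}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title[Polynomial Sequences at Mesoscopic Scales]{Gaussian Statistics of Polynomial Sequences\\ at All Mesoscopic Scales}
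\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11K06, 11K38, 60F05, 37A50, 60L20}
\keywords{Polynomial sequences; mesoscopic statistics; discrepancy; joinings; rough paths}

\begin{abstract}
We show that the values modulo one of a random polynomial of degree at least three obey Lindeberg's central limit theorem, for arbitrary test functions of bounded variance. The test functions may depend on the length $N$ of the sequence and may oscillate at any scale. In particular, for most polynomials, the number of the first $N$ values in a randomly placed short arc is asymptotically Gaussian, with Poissonian mean and variance, whenever the arc is long compared with $1/N$. We also find the limit law of the discrepancy, and we show that the theta rough path of the quadratic case is replaced by the Brownian rough path. The method of moments is not available for these problems. The proof rests on a rigidity theorem: an ergodic stationary field without jumps, whose spectrum is spread along the cone over the twisted cubic, is Gaussian.
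\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Quadratic Weyl sums converge to the theta process of Cellarosi and Marklof \cite{CM}, and Cellarosi and Selk \cite{CS} lifted this limit to a rough path. The limit is not Gaussian. In this paper we prove that from degree three on, a random polynomial modulo one fluctuates like a sequence of independent points at every scale above the mean spacing.

\subsection{Theta Sums and Sums of Higher Degree}
Let $\T=\R/\Z$ and $\e(z)=e^{2\pi iz}$. Consider the sums $\sum_{n\le N}f(P(n))$, where $f$ has mean zero on $\T$ and the polynomial $P$ has random coefficients.

If $P$ is linear and $f$ is a centered indicator, Kesten \cite{Kesten} found a Cauchy limit law. If $P$ is quadratic and $f=\e$, the limit law was found by Jurkat and van Horne \cite{JvH} and by Marklof \cite{Marklof}, and it has heavy tails. Both cases are explained by a flow on a homogeneous space; see \cite{CM,DF}.

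No such flow is known in higher degree, and the problem of finding limit theorems there is raised in \cite{CM}. The available results concern the size of the sums. They include the Vinogradov mean value theorem \cite{BDG}, effective equidistribution of nilflows \cite{FF}, and almost everywhere lower bounds \cite{CKMS}. High moments of the normalized sums diverge, because of polynomials with very small coefficients.

\subsection{Statistics at Small Scales}
When $f$ is the indicator of an arc of length $\delta_N\to0$, the sum measures the local statistics of the sequence. In the spirit of the Berry--Tabor conjecture \cite{BT}, these should be the statistics of independent points. The counts should be Poisson when $N\delta_N$ is constant, and Gaussian in the \emph{mesoscopic} range $N\delta_N\to\infty$.

Rudnick and Sarnak \cite{RS} proved that $\alpha n^d$, $d\ge2$, has Poissonian pair correlation for almost every $\alpha$. Higher correlations of $\alpha n^2$ were obtained in \cite{RSZ}, for special $\alpha$ and along subsequences. Mesoscopic central limit theorems are known for lacunary sequences \cite{Yesha} and for lattice points in thin annuli \cite{HR}. They use moments and cover restricted ranges of scales.

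\subsection{Main Result}
For $x\in\T^4$ put $P_x(n)=x_0+x_1n+x_2n^2+x_3n^3$.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $f_{N,n}:\T\to\R$, $1\le n\le N$, have mean zero and uniformly bounded $L^2$ norms. Suppose that, as $N\to\infty$,
\[
\frac1N\sum_{n=1}^N\|f_{N,n}\|_2^2\to v,\qquad
\frac1N\sum_{n=1}^N\int_{|f_{N,n}|>\varepsilon\sqrt N}f_{N,n}^2\to0\quad\text{for every }\varepsilon>0 .
\]
Let $x$ have any absolutely continuous law on $\T^4$. Then
\[
S_N(x)=\frac1{\sqrt N}\sum_{n=1}^Nf_{N,n}(P_x(n))
\]
converges in distribution to the centered normal law of variance $v$.
\end{theorem}

No smoothness is assumed, and each $f_{N,n}$ may be translated arbitrarily. The theorem therefore covers every degree $d\ge3$, with $x_4,\dots,x_d$ fixed or random. It is false in degree two, by \cite{CM}. Any four of the values $P_x(n)$ are independent under Lebesgue measure, but independence of bounded order does not imply a central limit theorem \cite{BP}.

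\begin{corollary}[Mesoscopic statistics]\label{cor:meso}
Let $d\ge3$, $\delta_N\to0$ and $N\delta_N\to\infty$. Let $\mathcal N_x(y)$ be the number of $n\le N$ with $x_1n+\dots+x_dn^d\in[y,y+\delta_N]$ modulo one. Then
\[
\sup_{s\in\R}\Big|\operatorname{Leb}\big\{y\in\T:\ \mathcal N_x(y)\le N\delta_N+s\sqrt{N\delta_N}\big\}-\int_{-\infty}^s\frac{e^{-r^2/2}}{\sqrt{2\pi}}\,dr\Big|\longrightarrow0
\]
in measure, as a function of $x\in\T^d$.
\end{corollary}

The condition $N\delta_N\to\infty$ is necessary, since $\mathcal N_x$ is an integer.

\begin{corollary}[Discrepancy]\label{cor:disc}
Let $d\ge3$, let $x$ have an absolutely continuous law on $\T^d$, and put
\[
D_N=\sup_{\text{arcs }I}\big|\#\{n\le N:x_1n+\dots+x_dn^d\in I\}-N|I|\big|.
\]
Then $D_N/\sqrt N$ converges in distribution to $\max b-\min b$, where $b$ is a standard Brownian bridge.
\end{corollary}

The counterpart of the main theorem of \cite{CS} is Corollary \ref{cor:rough}.

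\section{Stationary Fields on the Cone}
Let $U$ be the additive group of real polynomials of degree at most three. A \emph{system} is a standard probability space $(\Omega,\mu)$ with a measure preserving action $\omega\mapsto\omega q$ of $U$. We write $(V\circ q)(\omega)=V(\omega q)$, and $\|\cdot\|$ is the $L^2$ norm. The \emph{spectrum} of $V$ is the support of its spectral measure on $U^*$. The spectrum of a product lies in the sum of the spectra, when these are compact.

Fix $\Lambda>1$, put $\operatorname{ev}_u(q)=q(u)$, and let
\[
\mathcal C=\{y\operatorname{ev}_u:\ 0\le u\le1,\ 1\le y\le\Lambda\}\subset U^*.
\]
If $V$ has spectrum in $\mathcal C$, then $gV$ denotes the result of applying the spectral multiplier $g(u,y)$. Smooth multipliers are convolutions with Schwartz functions, so they are bounded on $L^4$. The \emph{density} of a spectral measure means the density of its $u$-marginal.

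Fix a smooth partition of unity $\phi_{h,i}(u)=\phi(u/h-i)$, $i\in\Z$, with $\phi$ real and supported in $[-1,1]$.

\begin{definition}
A \textbf{field} is a function $V\in L^4(\Omega)$ with spectrum in $\mathcal C$, whose spectral measure has a density, and which has no jumps:
\[
\sum_i\|\phi_{h,i}V\|_4^4\to0\qquad\text{as }h=2^{-k}\to0 .
\]
The fields of a system form a complex vector space $\cE$.
\end{definition}

\begin{theorem}[Rigidity]\label{thm:rigid}
In an ergodic system, the real part of every field is Gaussian.
\end{theorem}

Foia\c s and Str\u atil\u a \cite{FS} proved a statement of this kind for spectra in Kronecker sets, and Parreau \cite{Parreau} extended it to independent Helson sets. Those sets satisfy no additive relations, whereas $\mathcal C$ satisfies many. Only relations of length at most four are absent, and this gives the first lemma.

\begin{lemma}\label{lem:wick}
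In an ergodic system, the joint fourth moments of fields and their conjugates are those of Gaussian variables with the same covariances. In particular $\|V\|_4^4=2\|V\|^4$. The space $\cE$ is closed in $L^2$.
\end{lemma}
\begin{proof}
Let $Y=\Re V$ and $Y_i=\Re\phi_{h,i}V$. Any four distinct functionals $\operatorname{ev}_u$ are linearly independent. Hence $\E Y_iY_{i'}Y_kY_{k'}=0$ unless each index is within $2$ of another one. Quadruples of diameter at most $10$ contribute $O(\sum\|Y_i\|_4^4)=o(1)$.

The remaining quadruples consist of two distant pairs. The spectra of the two products meet only at $0$, so the expectation factors, by ergodicity. Letting $h\to0$ gives $\E Y^4=3(\E Y^2)^2$, and polarization gives the first claim.

An $L^2$ limit $V$ of fields is therefore an $L^4$ limit. It satisfies $\|\phi_{h,i}V\|_4^4=2\|\phi_{h,i}V\|^4$ and has a density, so it is a field.
\end{proof}

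We refer to this lemma as Wick's formula.

\begin{lemma}\label{lem:limit}
Let $V_n$ have spectrum in $\mathcal C$, on arbitrary systems. Suppose that the spectral measures converge weakly to a measure $\sigma$ of bounded density, and that
\[
\E(\Re gV_n)^4-3\big(\E(\Re gV_n)^2\big)^2\to0
\]
for every smooth multiplier $g$. Then a subsequence of the processes $(V_n\circ q)_{q\in U}$ converges in law. Almost every ergodic component of the limit is a field with spectral measure $\sigma$.
\end{lemma}
\begin{proof}
All derivatives in $q$ are bounded in $L^2$, so the processes are tight. Let $V$ be a limit. Second moments converge, since fourth moments are bounded.

By polarization, the covariance of $|gV_n|^2$ and $|gV_n|^2\circ q$ tends to $|r(q)|^2$, where $r$ is the Fourier transform of $|g|^2\sigma$. Balls of radius $1/R$ have $\sigma$-measure $O(1/R)$, so
\begin{equation}\label{eq:decay}
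\avg_{|q|\le R}|r(q)|^2\ll1/R .
\end{equation}
By Fatou's lemma, the ergodic averages of $|gV|^2$ tend to the constant $\int|g|^2d\sigma$. Thus almost every component has spectral measure $\sigma$. Fatou's lemma also gives $\sum_i\|\phi_{h,i}V\|_4^4\ll h$. This is summable over $h=2^{-k}$, so almost every component has no jumps.
\end{proof}

\section{Strategy of Proof of the Main Theorem}
Adding a small polynomial to $P_x$ preserves Lebesgue measure. In the limit, the part of $S_N$ with frequencies of a given size becomes a mixture of fields. Section \ref{sec:limit} deduces Theorem \ref{thm:main} from Theorem \ref{thm:rigid} in this way.

In Sections \ref{sec:group}--\ref{sec:lower} we assume that Theorem \ref{thm:rigid} is false, and proceed as follows.
\begin{enumerate}
\item We choose a field that is as far from Gaussian as possible. Its Euler--Lagrange equation forces all self-joinings near the diagonal to come from a Lie group $G$.
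\item In the Lie algebra of $G$ we select an abelian subalgebra $E$ with an extremal order of vanishing, and we define an integer $\mathsf d$. This step needs degree three.
\item Nearby orbits of $E$ drift apart linearly. Hence about $K^{\mathsf d}$ patterns describe a field along orbit pieces of size $K$.
\item The group $G$ produces about $K^{\mathsf d+1}$ distinct patterns, which is a contradiction.
\end{enumerate}
Several ingredients have well-known models. The drift of nearby orbits comes from Ratner \cite{Ratner}, and the saturation in Section \ref{sec:group} follows Austin \cite{Austin}. Lemma \ref{lem:transport} is a velocity averaging lemma in the sense of \cite{GLPS}. The partitions in the appendix resemble the outlier removal of \cite{DV}.

\section{An Extremal Field and its Symmetries}\label{sec:group}
Call a field in an ergodic system \emph{admissible} if its density is at most $1$. Fields of bounded density are dense in $\cE$, so some admissible field has non-Gaussian real part. Hence there are $t,\vartheta\in\R$ and $\varepsilon>0$ for which
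\[
\Psi(V)=e^{t^2\|V\|^2/4}\,\E\cos(t\Re V+\vartheta)-\cos\vartheta-\varepsilon\|V\|^2
\]
takes a positive value. By Lemmas \ref{lem:wick} and \ref{lem:limit}, $\Psi$ attains its maximum over all admissible fields in all ergodic systems, at some $X\ne0$. A \emph{copy} is a field $Y$ in an ergodic system such that $(Y\circ q)_q$ has the law of $(X\circ q)_q$.

\begin{lemma}\label{lem:compact}
There are $\delta>0$ and a finite function $n(r)$ with the following property. In any ergodic system, an $r$-separated set of copies lying within $2\delta$ of a given copy has at most $n(r)$ elements.
\end{lemma}
\begin{proof}
Regard $\cE$ as a real Hilbert space, and let $\Pi$ be the projection onto it. The admissible fields form a closed convex set $\mathcal Q$, on which every copy $Y$ maximizes $\Psi$. The first order condition reads
\[
Y=\operatorname{proj}_{\mathcal Q}\Pi F(Y),\qquad F(z)=\kappa\big(\tfrac t2\varphi z-\sin(t\Re z+\vartheta)\big),
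\]
where $\varphi=\E\cos(t\Re X+\vartheta)$ and $\kappa=te^{t^2\|X\|^2/4}/(2\varepsilon)$.

For $v\in\cE$ we have $\Pi\Re v=v/2$. So the derivative of $\Pi F$ at $Y$ is
\[
Tv=-\kappa t\,\Pi(\gamma\Re v),\qquad\gamma=\cos(t\Re Y+\vartheta)-\varphi .
\]
Let $(v_i)$ be an orthonormal basis. By Wick's formula, the variables $\Re v_i\Re v_k-\frac12\delta_{ik}$, $i\le k$, are orthogonal and have norm at most $1$. Since $\E\gamma=0$, Bessel's inequality bounds the Hilbert--Schmidt norm of $T$, independently of the system.

Let $Y_1,Y_2$ be copies within $2\delta$ of $Y$. Projection onto $\mathcal Q$ is a contraction, $F''$ is bounded, and the $L^2$ and $L^4$ norms are proportional on $\cE$. Therefore
\[
\|Y_1-Y_2\|\le\|T(Y_1-Y_2)\|+O(\delta\|Y_1-Y_2\|).
\]
Take $\delta$ small, and approximate $T$ within $1/4$ in norm by an operator of bounded rank. This operator embeds the copies near $Y$, with bounded distortion, in a bounded subset of a space of bounded dimension.
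\end{proof}

A \emph{joining} of $\Omega$ is a $U$-invariant measure $J$ on $\Omega^2$ with both marginals equal to $\mu$. Its \emph{Gram operator} $B$ on $\cE$ is defined by
\[
\langle BV,V'\rangle=\int V(\omega')\overline{V'(\omega)}\,dJ(\omega,\omega').
\]
It is a contraction commuting with $U$.

\begin{proposition}\label{prop:group}
There are an ergodic system $\Omega$ with $\cE\ne0$ and a Lie group $G$ acting on it, such that $U$ acts through the center of $G$ and the following hold.
\begin{enumerate}
\item[(a)] The representation $\pi(c)V=V\circ c$ of $G$ on $\cE$ is faithful.
\item[(b)] If the Gram operators $B_n$ of ergodic joinings tend weakly to the identity, then $B_n=\pi(c_n)$ for large $n$, with $c_n\to1$ in $G$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $Y$ be a copy and $k\ge1$. By Lemma \ref{lem:compact}, some ergodic extension contains a $1/k$-separated set of copies within $2\delta$ of $Y$ that is as large as possible. Form a tower of ergodic extensions in which this is done for every $k$ and for a countable dense set of copies from each stage.

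In the inverse limit, let $\cV_0$ be the closure of the set of copies from finite stages. In any further ergodic extension, a copy within $\delta$ of $\cV_0$ is within $1/k$ of $\cV_0$ for all $k$, so it lies in $\cV_0$. Let $\cV\subset\cV_0$ be the set of copies joined to $X$ by finite chains of copies with steps shorter than $\delta$. Let $\Omega_0$ be the factor generated by $\cV$. Two ergodic extensions of $\Omega_0$ have a common ergodic extension. Hence $\cV$ remains the whole chain component of $X$ in every ergodic extension of $\Omega_0$.

Consider an ergodic joining of $\Omega_0$ in which the two versions of $X$ are less than $\delta$ apart. The two versions of $\cV$ then coincide. So the joining is the graph of an element of the group $G_0$ of automorphisms commuting with $U$.

By Lemma \ref{lem:compact}, the set of copies reached from $X$ in a given number of steps is totally bounded. By the Arzel\`a--Ascoli theorem, $\{c\in G_0:\|X\circ c-X\|\le\delta/2\}$ is compact. Thus $G_0$ is locally compact.

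The Gleason--Yamabe theorem \cite{Tao} gives an open subgroup $G_1$ with arbitrarily small compact normal subgroups $G_2$ such that $G_1/G_2$ is a Lie group. Choose $G_2$ so that it moves $X$ by at most $\delta'=\min(\delta,\|X\|)/20$. Let $\cE$ be the space of $G_2$-invariant fields. It contains an element within $\delta'$ of $X$. The kernel of $G_1$ on $\cE$ moves $X$ by at most $2\delta'$, so it is compact, and we may replace $G_2$ by it. Put $G=G_1/G_2$, and let $\Omega$ be the factor of $G_2$-invariant sets. This gives (a).

For (b), lift the joinings to ergodic joinings of $\Omega_0$. The two versions of $X$ are at distance at most $2\delta'+o(1)$. So the lifts are graphs of elements $c_n$ in a compact set. Every limit point $c$ acts trivially on $\cE$. Along a subsequence tending to $c$, replace $c_n$ by $c_nc^{-1}$.
\end{proof}

We fix this system from now on. We may assume that $\Omega$ is a compact metric space on which $G$ acts continuously \cite{Mackey,Var}.

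\section{Polynomial Families of Symmetries}\label{sec:families}
Since $\pi$ commutes with the multipliers, there are direct integral decompositions
\[
\cE=\int_{[0,1]}^\oplus\cE_u\,du,\qquad\pi=\int_{[0,1]}^\oplus\pi_u\,du .
\]
Gram operators decompose in the same way. Let $\fg$ be the Lie algebra of $G$, and let $\fk_u$ be that of $\ker\pi_u$. Each $\fk_u$ is an ideal. Only $0$ lies in almost all of them.

\begin{definition}
A \textbf{family} is a polynomial $z\in\fg[t]$. It has \textbf{order} at least $j$ if, for almost every $u$, it is divisible by $(t-u)^j$ modulo $\fk_u$. It has \textbf{type} $(j,m)$ if, in addition, its degree is at most $m$.
\end{definition}

For example, $z_0(t)=(\,\cdot-t)^3\in U$ gives a nonzero family of type $(3,3)$.

\begin{lemma}\label{lem:merge}
\textup{(a)} A nonzero family of type $(j,m)$ has $j\le m$ and $j<\dim\fg$.

\textup{(b)} Suppose that a nonzero polynomial $Z\in\fg[t_1,\dots,t_k]$ has type $(j_i,m_i)$ in the variable $t_i$, for each $i$. Then there is a nonzero family of type $(\sum j_i,\sum m_i)$.
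\end{lemma}
\begin{proof}
(a) Let $k$ be the dimension of the span of the coefficients of $z$. By the Wronskian criterion, $z(u),\dots,z^{(k-1)}(u)$ span that space for all but finitely many $u$. If $j\ge k$, the space lies in almost every $\fk_u$, which is impossible.

(b) Write $Z=(t_1-t_2)^lZ'$ with $l$ maximal. By unique factorization, $Z'$ is still divisible by $\prod(t_i-u)^{j_i}$ modulo $\fk_u$. Put $t_2=t_1$ and repeat.
\end{proof}

Give the type $(j,m)$ the \emph{weight} $m-\frac72(j-2)$. By part (a), there is a least weight $w_*$ among types of nonzero families. The example $z_0$ shows that $w_*\le-\frac12$. Fix a nonzero family $z$ of a type $(j,m)$ with weight $w_*$. Then $j\ge3$, and $m=3$ if $j=3$. The types
\begin{equation}\label{eq:forbidden}
(2j-2,2m),\qquad(j+1,m+3),\qquad(j-1,m-4)
\end{equation}
have weights $2w_*$, $w_*-\frac12$ and $w_*-\frac12$. So every family of one of these types is zero.

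Let $E$ be the span of the coefficients of $z$. Any two families $\ell,\ell'$ of type $(j-1,m)$ have commuting coefficients, by Lemma \ref{lem:merge}(b) applied to $[\ell(t_1),\ell'(t_2)]$. In particular $E$ is abelian, and it acts on $\Omega$ through the exponential map. Let $\cE^E$ be the space of fields that it fixes.

Let $\cL$ be the space of families of type $(j-1,m)$ whose coefficients act trivially on $\cE^E$. Put $\mathsf d=\dim\cL$, and let $\fa\supset E$ be the span of all their coefficients. This is an abelian algebra.

\begin{lemma}\label{lem:count}
There are families $f_1,\dots,f_n\in\fa[t]$, linearly independent over $\R(t)$ and of orders at least $o_1,\dots,o_n\ge1$, with $\sum o_i\ge\mathsf d+1$.
\end{lemma}
\begin{proof}
Let $M_i$ be the $\R(t)$-span of the families in $\fa[t]$ of order at least $i$, and let $r_i=\dim M_i$. It suffices to show that $\sum_{i\ge1}r_i>\mathsf d$. Note that $r_j\ge1$.

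Differentiation induces an injection $M_i/M_{i+1}\to M_{i-1}/M_i$. So the sequence $(r_i)$ is convex, and it decreases strictly until it reaches $0$.

If $\ell\in\cL$ is divisible by $t$, then $\ell/t\in\cL$. The values $\ell(0)$ span a space of dimension at most $r_{j-1}$. By \eqref{eq:forbidden}, no nonzero $\ell\in\cL$ is divisible by $t^4$. Hence $\mathsf d\le4r_{j-1}$.

This settles the case $j\ge5$. For $j=4$, use $r_2+r_4\ge2r_3$ and $r_1>r_3$. For $j=m=3$, Lemma \ref{lem:merge}(a) shows that no nonzero $\ell$ is divisible by $t^2$. Then $\mathsf d\le2r_2<r_1+r_2+r_3$.
\end{proof}

\section{An Upper Bound for the Number of Patterns}\label{sec:upper}
A field has a joint spectral measure in the variables $(u,\xi)\in[0,1]\times E^*$. On its support, the polynomial $p_\xi(t)=\xi(z(t))$ vanishes to order at least $j$ at $u$. Call the field \emph{tame} if its density is bounded and the support lies in a finite union of compact sets, on each of which this order is constant. The order is infinite when $\xi=0$. Tame fields form a dense subspace of $\cE$.

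For two points of the support of a tame field, with $|u-u'|$ small and $\xi,\xi'$ not both zero,
\begin{equation}\label{eq:resolve}
|u-u'|\ll|\xi-\xi'| .
\end{equation}
Indeed, suppose that the order $k$ of $p_\xi$ at $u$ is at most that of $p_{\xi'}$ at $u'$. Then $p_{\xi'}^{(k-1)}(u')=0$, while $|p_\xi^{(k-1)}(u')|\gg|u-u'|$.

Let $\B_U$ and $\B_E$ be Euclidean unit balls, with normalized Lebesgue measure.

\begin{proposition}\label{prop:upper}
Let $V_1,\dots,V_k$ be tame and let $\varepsilon>0$. For arbitrarily large $K$, there is a measurable map $Z:\Omega\to L^2(\B_E)^k$ with at most $K^{\mathsf d+1/2}$ values such that
\[
\E\sum_{i\le k}\avg_{e\in\B_E}|V_i(\omega\cdot Ke)-Z_i(\omega)(e)|^2\le\varepsilon .
\]
\end{proposition}

\subsection{Limits of pairs of orbits}
Extend $V_1,\dots,V_k$ to a sequence of tame fields with dense span, such that the suprema of the densities are summable. For a Gram operator $B$ put
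\[
\rho(B)=2\sum_i\Re\langle(1-B)V_i,V_i\rangle=\int_0^1\rho_u(B(u))\,du .
\]
The integrand is nonnegative and bounded. Also $\rho(B)\to0$ if and only if $B\to1$ weakly.

Let $H=U\times E$ and $\B=\B_U\times\B_E$. For $K\ge R$ and $w=(q,e)\in H$, write $\omega[w]=\omega\cdot(Rq,Ke)$. Put
\[
d_{R,K}(\omega,\omega')^2=\avg_{w\in\B}\sum_i|V_i(\omega[w])-V_i(\omega'[w])|^2 .
\]

Fix a countable family of functions $F\in L^1(\Omega)$. There are sets $\Omega_R$ with $\mu(\Omega_R)\to1$ and the following property. If $K_n\ge R_n\to\infty$ and $\omega_n\in\Omega_{R_n}$, then $F(\omega_n[w])\to\E F$ as tempered distributions in $w$. To see this, use product test functions. The mean ergodic theorem handles the average over $U$, and the maximal ergodic inequality for $E$ gives uniformity in $K$. The same argument for $|F|$, with a weight of polynomial decay, controls the growth in $w$.

We include in the family a dense set of continuous functions $F'$ and the tails of $\sum|V_i|^2$. We also include $|1_IV-F'|^4$, for dyadic intervals $I$ and $\mathbb Q(i)$-linear combinations $V$ of the $V_i$. Integrals of products of at most four such fields then pass to the limit below.

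Given two sequences $\omega_n,\omega_n'$ as above, push Lebesgue measure forward by $w\mapsto(w,\omega_n[w],\omega'_n[w])$. A subsequence converges to a measure $dw\,dJ_w$, where each $J_w$ is an $H$-invariant joining. Let $B_w$ be its Gram operator. Then $d_{R_n,K_n}(\omega_n,\omega_n')^2\to\avg_\B\rho(B_w)$.

Let $h_1(u),\dots,h_{j+1}(u)\in H$ be the vectors
\[
z_0(u),\ z_0'(u)\in U,\qquad z(u),\ z'(u),\dots,z^{(j-2)}(u)\in E ,
\]
and let $N_u$ be their span. No nonzero functional annihilates $N_u$ for infinitely many $u$. By compactness, uniformly over unit vectors $\zeta\in H^*$,
\begin{equation}\label{eq:nondeg}
\operatorname{Leb}\{u:\max_i|\zeta(h_i(u))|\le r\}\to0\qquad\text{as }r\to0 .
\end{equation}

\begin{lemma}\label{lem:transport}
\textup{(a)} For almost every $u$, the function $w\mapsto B_w(u)$ is invariant under translation by $N_u$, up to null sets.

\textup{(b)} For almost every $w$, almost every $U$-ergodic component of $J_w$ has Gram operator $B_w$.
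\end{lemma}
\begin{proof}
Let $V$ be one of our combinations. Let $I$ run over the dyadic intervals of a small length $h$, and put $V_I=1_IV$. Set
\[
g_{n,I}(w)=V_I(\omega_n'[w])\overline{V_I(\omega_n[w])} .
\]
For almost every $\omega$, the Fourier transform of $V_I$ along the $H$-orbit of $\omega$ is supported in the $H$-spectrum of $V_I$. We may assume this on $\Omega_R$.

Take two spectral points $(u_1,\xi_1)$, $(u_2,\xi_2)$ of $V_I$, and let $i\le j-2$. Then $|(\xi_1-\xi_2)(z^{(i)}(u_1))|\ll|u_1-u_2|^2$. By \eqref{eq:resolve},
\[
|(\xi_1-\xi_2)(z^{(i)}(u))|\ll h|\xi_1-\xi_2|\qquad(u\in I).
\]
The same holds for $U$ and $z_0$. These inequalities are unaffected by dilating $U$ and $E$ separately. So the Fourier transform of $g_{n,I}$ is supported in the cone
\[
\Sigma_I=\{\zeta:\ |\zeta(h_i(u))|\le Ch|\zeta|\text{ for all $i$ and all }u\in I\}.
\]
The same is true of the weak limit $\int_I\langle B_w(u)V(u),V(u)\rangle\,du$. Divide by $h$ and let $I$ shrink to a Lebesgue point $u$. The bounded function $w\mapsto\langle B_w(u)V(u),V(u)\rangle$ then has Fourier support in $N_u^\perp$. This proves (a).

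For (b), let $b_w$ be the random variable $\langle BV,V\rangle$, where $B$ is the Gram operator of a random component of $J_w$. Its mean $\bar b_w$ is the weak limit of $g_n=\sum_Ig_{n,I}$. Let $\psi$ be a positive Schwartz function with Fourier support in the unit ball. By Jensen's inequality,
\[
\int\psi^2\,\E|b_w|^2\,dw\le\lim\|\psi g_n\|_2^2 .
\]
In the limit, the frequencies $|\zeta|\le1/h$ contribute at most $\|\psi\bar b\|_2^2$. By \eqref{eq:nondeg}, a frequency with $|\zeta|>1/h$ lies within distance $1$ of only $o(1/h)$ of the cones $\Sigma_I$. So these frequencies contribute at most
\[
o(1/h)\sum_I\|V_I\|_4^4=o(1)\qquad(h\to0),
\]
by Wick's formula. Hence $b_w$ has variance zero. Polarization finishes the proof.
\end{proof}

\subsection{The drift is linear}
We identify a linear map $\ell:E\to\fg$ with the family $\ell(z(t))$.

\begin{lemma}\label{lem:drift}
There is $\varepsilon_0>0$ such that, if $\avg_\B\rho(B_w)\le\varepsilon_0^2$, then
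\[
B_{(q,e)}=\pi\big(\exp(\ell(e))\,c_0(q)\big)\qquad\text{for almost all }(q,e)\in H .
\]
Here $\ell$ lies in a fixed bounded subset of $\cL$, and $c_0$ lies in a fixed compact set of continuous maps $U\to G$.
\end{lemma}
\begin{proof}
\emph{Step 1: $\rho(w):=\rho(B_w)$ is uniformly small on $\frac12\B$.} Let $\nu$ be the law of $y=\sum s_ih_i(u)$, where $u$ is uniform on $[0,1]$ and the $s_i$ are uniform on a short interval. By Lemma \ref{lem:transport}(a), $\rho(w)$ is the mean of $\rho_u(B_{w+y}(u))$.

Given $\eta>0$, choose a neighborhood $\mathcal O$ of $1$ with $\int\sup_{c\in\mathcal O}\rho_u(\pi_u(c))\,du<\eta$. By Lemma \ref{lem:transport}(b) and Proposition \ref{prop:group}, $B_{w+y}\in\pi(\mathcal O)$ whenever $\rho(w+y)$ is small enough. Markov's inequality gives $\rho\le\eta+C_\eta\,\rho*\nu$ almost everywhere.

Iterating gives the same bound with $\nu^{*k}$, $k=\dim H$, and another constant. The measure $\nu^{*k}$ is absolutely continuous, since $N_{u_1}+\dots+N_{u_k}=H$ for almost all $u_1,\dots,u_k$. We may assume that it is supported in $\frac12\B$. As $\rho$ is bounded, the claim follows. So $B_w=\pi(c(w))$ on $\frac12\B$, with $c(w)$ as close to $1$ as we wish.

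\emph{Step 2: small solutions are polynomials.} Let $D$ be a measurable map from a convex open subset of $H$ to $\fg$. Suppose that $|D|<r$ and that $\pi_u(\exp D)$ is $N_u$-invariant for almost every $u$.

Let $S_r$ be the set of $u$ such that, for $|a|,|a'|<r$, the equality $\pi_u(\exp a)=\pi_u(\exp a')$ implies $a-a'\in\fk_u$. These sets increase to a set of full measure as $r\to0$. A decreasing chain of finite-dimensional spaces stabilizes. So we can fix $r$ such that the types $(j-1,m)$ and $(2,3)$ may be tested on almost every $u\in S_r$ alone.

Mollify $D$. At each point, the derivative of $D$ along $z(t)$ is a family of type $(j-1,m)$, and the derivative along $z_0(t)$ is a family of type $(2,3)$. Higher derivatives have these types in each variable. By Lemma \ref{lem:merge} and \eqref{eq:forbidden},
\[
\partial_e^2D=0,\qquad\partial_q\partial_eD=0,\qquad[\partial_eD,\partial_qD]=0,\qquad\partial_q^{\dim\fg}D=0 .
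\]
Removing the mollifier gives $D=\ell(e)+D_0(q)$. Here $\ell$ has type $(j-1,m)$, $D_0$ is a polynomial of bounded degree, and $\ell(e)$ commutes with $D_0(q)-D_0(0)$. For almost every $u$, this polynomial is $N_u$-invariant modulo $\fk_u$ on all of $H$.

Apply this first to $\log c$, which is therefore continuous, and then to $\log(c(w)c(0)^{-1})$. We obtain $c(q,e)=\exp(\ell(e))c_0(q)$ on $\frac12\B$, with $c_0=\exp(D_0)c(0)$. We use this formula to define $c$ on $H$.

\emph{Step 3: continuation.} The operators $\tilde B_w=B_w\pi(c(w))^{-1}$ are Gram operators of ergodic joinings, and $\tilde B_w(u)$ is $N_u$-invariant. They equal $1$ on a Euclidean ball about $0$. Suppose that there is a largest such ball.

If $w$ is close to this ball, then by \eqref{eq:nondeg} the space $w+N_u$ meets its interior for all $u$ outside a set of small measure. So $\rho(\tilde B_w)$ is uniformly small on a slightly larger ball. There $\tilde B_w=\pi(\exp D(w))$, where $D$ is a polynomial by Step 2. It vanishes on an open set, so $D=0$. This contradiction shows that $\tilde B_w=1$ almost everywhere.

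Finally, $B_w$ commutes with $\pi(E)$, so it preserves $\cE^E$. By construction, its restriction to $\cE^E$ does not depend on $e$. Hence $\ell\in\cL$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Let $\varepsilon\le\varepsilon_0$. We claim that there is $C_\varepsilon$ such that the following holds for each $M\ge1$, all large $R$, and all $K\ge R$. A subset of $\Omega_R$ of $d_{R,K}$-diameter at most $\varepsilon$ contains at most $C_\varepsilon M^{\mathsf d}$ points that are $\varepsilon/2$-separated for $d_{R,MK}$.

Otherwise, take a sequence of counterexamples with $R\to\infty$, each with a fixed number of points. Apply Lemma \ref{lem:drift} to the first point paired with each of the others. Given $\eta>0$, if $C_\varepsilon$ is large, two of the resulting pairs satisfy $|\ell-\ell'|\le\eta/M$ and $\operatorname{dist}(c_0,c_0')\le\eta$ on $\B_U$. The relative position of the corresponding two points is
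\[
c_0(q)^{-1}\exp\big((\ell'-\ell)(e)\big)c_0'(q).
\]
For small $\eta$, this is close to $1$ on $\B_U\times M\B_E$, uniformly in $M$. That contradicts the separation and proves the claim.

Choose $M\ge2$ with $M^{1/4}\ge C_\varepsilon$, and then choose $R$ large. The pseudometric $d_{R,R}$ is separable. So most of $\Omega_R$ is covered by finitely many sets of diameter at most $\varepsilon$. By the claim, for $K=RM^s$ the same set is covered by $O(K^{\mathsf d+1/4})$ sets of $d_{R,K}$-diameter at most $\varepsilon$.

On each of these sets, approximate by the pattern of one of its points. Elsewhere, approximate by $0$. The mean square error on $\B$ is then as small as we wish. Finally, fix a value of $q$ at which the error is at most its average, and translate $\omega$ by $Rq$.
\end{proof}

\section{A Lower Bound for the Number of Patterns}\label{sec:lower}
\begin{proof}[Proof of Theorem \ref{thm:rigid}]
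The algebra $\fa$ acts faithfully on $\cE\ominus\cE^E$. Truncate a vector of maximal spectral type in this space. This gives a tame field $V$ of norm $1$ whose joint spectral measure $\sigma$ on $[0,1]\times\fa^*$ has compact support. The functionals $\xi$ in the support span $\fa^*$, and none vanishes on $E$. For $a\in\fa$ and a subset $A$ of the support, put
\[
\|a\|_A=\sup_{(u,\xi)\in A}|\xi(a)| .
\]
Apply Lemma \ref{lem:sep} to $\sigma$ and the families of Lemma \ref{lem:count}. It gives constants $\theta,c,k$ and, for large $K$, nested partitions of the support. Call the cells of the finest partition \emph{leaves}.

Divide $[0,1]$ into finitely many intervals $I$ on each of which \eqref{eq:resolve} holds. Fix a smooth probability density $\psi$ supported in $\B_E$. For a bounded function $g(u,\xi)$, define a vector in a finite sum of copies of $L^2(\psi)$ by
\[
\mathbf V_g(\omega)=\big(e\mapsto(g1_IV)(\omega\cdot Ke)\big)_I .
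\]
Let $\varepsilon$ be small in terms of $c$ and $k$. By Proposition \ref{prop:upper}, for arbitrarily large $K$ there is a map $Z$ with at most $K^{\mathsf d+1/2}$ values and $\E\|\mathbf V_1-Z\|^2\le\varepsilon^2$.

\emph{Each leaf can be read off from $Z$.} By Wick's formula, $\langle\mathbf V_g,\mathbf V_{g'}\rangle$ has mean $\int g\bar g'\,d\sigma$ and variance
\[
\sum_I\iint_{u,u'\in I}|g(u,\xi)|^2\,|g'(u',\xi')|^2\,\big|\hat\psi\big(K(\xi-\xi')|_E\big)\big|^2\,d\sigma\,d\sigma .
\]
Let $|g|,|g'|\le1$, and restrict these functions to leaves $A$ and $A'$. By \eqref{eq:resolve}, the variances sum to $O(1/K)$ over all pairs of leaves. They are $O(K^{-100})$ unless $A$ and $A'$ lie in equal or adjacent grid intervals. There are $O(K^{1-\theta/3})$ such pairs. By Cauchy--Schwarz,
\[
\E\sum_{A,A'}\Big|\langle\mathbf V_{g1_A},\mathbf V_{g'1_{A'}}\rangle-\int_{A\cap A'}g\bar g'\,d\sigma\Big|\ll K^{-\theta/6}.
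\]
Taking $g'=g$ gives $\E\sup_{|s_A|\le1}\|\sum_As_A\mathbf V_{g1_A}\|^2\le2$. Taking $g'=1$, and writing $Z=\mathbf V_1+(Z-\mathbf V_1)$, we obtain
\begin{equation}\label{eq:read}
\E\sum_A\Big|\langle\mathbf V_{g1_A},Z\rangle-\int_Ag\,d\sigma\Big|\le2\varepsilon
\end{equation}
for large $K$, uniformly in $|g|\le1$.

Choose an Auerbach basis for the seminorm of each leaf $A$. This gives functions $y_1,\dots,y_{\dim\fa}$, bounded by $1$, such that $\xi(a)=\sum\alpha_iy_i$ on $A$ with $|\alpha_i|\le\|a\|_A$. Using multi-indices $\nu$, define a measure on the set of leaves by
\[
\beta_\omega(A)=\sum_\nu\frac{4^{|\nu|}}{\nu!}\Big|\langle\mathbf V_{y^\nu1_A}(\omega),Z(\omega)\rangle-\int_Ay^\nu\,d\sigma\Big| .
\]
By \eqref{eq:read}, its expected total mass is $O(\varepsilon)$. By Taylor expansion on each leaf, every cell $A$ and every $a$ with $\|a\|_A\le\frac12$ satisfy
\begin{equation}\label{eq:taylor}
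\Big|\langle\mathbf V_{\e(\xi(a))1_A}(\omega),Z(\omega)\rangle-\int_A\e(\xi(a))\,d\sigma\Big|\le\beta_\omega(A).
\end{equation}

\emph{Counting.} Call a cell \emph{bad} for $\omega$ if $\beta_\omega(A)>\sqrt\varepsilon\,\sigma(A)$. The partitions are nested, so the union of the bad cells has expected measure $O(\sqrt\varepsilon)$. Let $\cG$ be the set of points that lie in a bad cell with probability at most $1/(2k)$. For small $\varepsilon$ we have $\sigma(\cG)\ge1-c$.

Lemma \ref{lem:sep} gives $k$ points of $\cG$ and a set $\cF\subset\fa$ with at least $K^{\mathsf d+3/4}$ elements. With probability at least $\frac12$, none of these points lies in a bad cell. Let $\Omega'$ be a subset of this event on which $Z$ is constant, with $\mu(\Omega')\ge\frac12K^{-\mathsf d-1/2}$.

Let $a$ be a nonzero difference of elements of $\cF$, and let $A$ be the cell supplied by the lemma. Almost surely $\mathbf V_{1_A}(\omega\cdot a)=\mathbf V_{\e(\xi(a))1_A}(\omega)$. If $\omega$ and $\omega\cdot a$ both lie in $\Omega'$, two applications of \eqref{eq:taylor} give
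\[
2\sqrt\varepsilon\,\sigma(A)\ge\Re\int_A(1-\e(\xi(a)))\,d\sigma\ge8\int_A\xi(a)^2\,d\sigma\ge8c\,\sigma(A).
\]
This is false for small $\varepsilon$. So the translates of $\Omega'$ by $\cF$ are disjoint up to null sets. Hence $K^{\mathsf d+3/4}\le2K^{\mathsf d+1/2}$ for arbitrarily large $K$, a contradiction.
\end{proof}

\section{Limit Theorems}\label{sec:limit}
Expectations now refer to Lebesgue measure on $\T^4$. Any four of the values $P_x(n)$ are independent and uniform. Hence the fourth cumulants of sums such as $S_N$ are the sums of the fourth cumulants of their terms.

Truncating $f_{N,n}$ at height $\varepsilon_N\sqrt N$, with $\varepsilon_N\to0$ slowly, and recentering changes $S_N$ by $o(1)$ in $L^2$. We may therefore assume that
\begin{equation}\label{eq:lyap}
\|f_{N,n}\|_2\le B,\qquad N^{-2}\sum_n\|f_{N,n}\|_4^4\to0 .
\end{equation}
For $M>0$, the \emph{action at scale $M$} of $q\in U$ on $\T^4$ adds $M^{-1}q(n/N)$ to $P_x(n)$.

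\begin{proposition}\label{prop:single}
Assume \eqref{eq:lyap}, and suppose that all frequencies $k$ of the $f_{N,n}$ satisfy $M_N\le|k|\le\Lambda M_N$. Then, for the action at scale $M_N$,
\[
\limsup_{N\to\infty}\Big\|\avg_{|q|\le R}e^{iS_N\circ q}-e^{-\Var(S_N)/2}\Big\|\ll_BR^{-1/4}.
\]
\end{proposition}
\begin{proof}
The function $\e(kP_x(n))$ has spectrum $\{(k/M_N)\operatorname{ev}_{n/N}\}$. So the part of $S_N$ with $k>0$ has spectrum in $\mathcal C$. By \eqref{eq:lyap}, it satisfies the hypotheses of Lemma \ref{lem:limit} along a subsequence.

By Theorem \ref{thm:rigid}, every limit of $(S_N\circ q)_q$ is a stationary Gaussian process $Y$. Its covariance $r$ satisfies \eqref{eq:decay}, with a constant depending only on $B$. The covariance of $e^{iY}$ and $e^{iY\circ q}$ is at most $|r(q)|$ in modulus, and the bound follows.
\end{proof}

\begin{proof}[Proof of the Main Theorem \ref{thm:main}]
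\emph{Splitting into scales.} Fix $L\ge2$ and $\Gamma\ge2$. Divide the frequencies into the ranges $\Gamma^l\le|k|<\Gamma^{l+1}$. Discard the residue class of $l$ modulo $L$ that carries the least variance. This changes $S_N$ by at most $B/\sqrt L$ in $L^2$.

What remains is $\sum_jY_j$, where $Y_j$ has frequencies in $[M_j,\Lambda M_j]$, with $\Lambda=\Gamma^{L-1}$ and $M_{j+1}=\Gamma\Lambda M_j$. Let $\sigma_j^2=\Var Y_j$. Call $j$ \emph{small} if $\sigma_j\le\alpha$, and \emph{large} otherwise. Let $Q=\sum_{j\text{ small}}Y_j^2$. Four-wise independence, \eqref{eq:lyap} and the Littlewood--Paley inequality on $\T$ give
\begin{equation}\label{eq:small}
\Var Q+\sum_{j\text{ small}}\E Y_j^4\ll_B\alpha^2+o(1).
\end{equation}
They also show that each $Y_j$ satisfies \eqref{eq:lyap}.

We use a variant of McLeish's argument \cite{McLeish}. Let $\chi$ be smooth and compactly supported, with $\chi(\tau)=e^{\tau/2}$ on $[0,B^2+1]$. Define the bounded variables
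\[
W_j=\exp\Big(i\sum_{l\le j}Y_l+\frac12\sum_{\text{large }l\le j}\sigma_l^2\Big)\,\chi\Big(\sum_{\text{small }l\le j}\min(Y_l^2,1)\Big).
\]
For the action at scale $M_j$,
\[
\|W_{j-1}\circ q-W_{j-1}\|\ll|q|\,\varepsilon_j,\qquad\varepsilon_j=\sum_{l<j}\Gamma^{l-j}\sigma_l .
\]
If $j$ is large, average over $|q|\le R$ and apply Proposition \ref{prop:single}. This gives
\[
|\E(W_j-W_{j-1})|\ll R/\Gamma+R^{-1/4}+o(1).
\]
There are at most $B^2/\alpha^2$ large indices. If $j$ is small, then
\[
W_j-W_{j-1}=iW_{j-1}Y_j+O\big(|Y_j|^3+Y_j^2\,1_{Q>B^2+1}\big).
\]
Integration by parts in $x_0$ gives $|\E W_{j-1}Y_j|\ll\varepsilon_j\sigma_j$, and $\sum\varepsilon_j\sigma_j\ll1/\Gamma$. By \eqref{eq:small}, the other terms contribute $O(\alpha)+o(1)$ in total. Likewise, the last $W_j$ is within $O(\alpha)+o(1)$ of $\exp(i\sum Y_l+\frac12\sum\sigma_l^2)$ in $L^1$.

Choose $L$, $\alpha$, $R$ and $\Gamma$ in this order. We obtain $\E e^{iS_N}-e^{-\Var(S_N)/2}\to0$ under \eqref{eq:lyap}. Since the $f_{N,n}$ may be multiplied by a constant, this proves the theorem for Lebesgue measure.

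\emph{Other laws.} Let $F_N=e^{isS_N}$ and $\tau\in\T^4$. The difference $S_N(x+\tau)-S_N(x)$ is again a sum of our type. Therefore
\begin{equation}\label{eq:auto}
\E F_N(x+\tau)\overline{F_N(x)}=e^{-s^2(v-r_N(\tau))}+o(1),\qquad r_N(\tau)=\E S_N(x+\tau)S_N(x).
\end{equation}
By orthogonality, $\int r_N^2\,d\tau\le B^4/N$. So the left side of \eqref{eq:auto} tends to a constant in $L^2(d\tau)$. Hence every nonconstant Fourier coefficient of $F_N$ tends to zero. It follows that $\int F_N\,g\to e^{-s^2v/2}$ for every probability density $g$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:meso}]
Fix $x_4,\dots,x_d$ and put $x_0=-y$. Take for $f_{N,n}$ the appropriate translates of $\delta_N^{-1/2}(1_{[0,\delta_N]}-\delta_N)$. They satisfy \eqref{eq:lyap}, because $N\delta_N\to\infty$.

If $\tau=(\tau_0,0,0,0)$ with $\tau_0\ne0$, then $r_N(\tau)\to0$. Integrating \eqref{eq:auto} in $\tau_0$ gives $\E|\int F_N\,dx_0|^2\to e^{-s^2}$, while $\E F_N\to e^{-s^2/2}$. So the characteristic function in $x_0$ converges in measure to $e^{-s^2/2}$, for each $s$. Esseen's smoothing inequality finishes the proof.
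\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:disc}]
Adding a uniform constant term does not change $D_N$. By Theorem \ref{thm:main}, the finite dimensional distributions of the empirical process converge to those of $b$.

Its increments $\Delta,\Delta'$ over adjacent intervals $I,I'$ satisfy $\E\Delta^2\Delta'^2\ll|I||I'|$, by four-wise independence. This gives convergence in the Skorokhod space \cite[Theorem 13.5]{Bill}. Tightness passes to absolutely continuous laws. Finally, $D_N/\sqrt N$ is the oscillation of the empirical process.
\end{proof}

\section{The Rough Path and Closing Remarks}
Let $f\in L^4(\T;\R^k)$ have mean zero. Let $X_N$ be the piecewise linear path on $[0,1]$ with $X_N(m/N)=N^{-1/2}\sum_{n\le m}f(P_x(n))$. Let $\mathbf X_N$ be its lift by Riemann--Stieltjes iterated integrals.

\begin{corollary}\label{cor:rough}
Let $x$ have an absolutely continuous law on $\T^4$, and let $2<p<3$. Then $\mathbf X_N$ converges in law, in the $p$-variation rough path topology, to the Stratonovich lift of Brownian motion with covariance $\int f\otimes f$.
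\end{corollary}
\begin{proof}
It suffices to prove the estimates below for Lebesgue measure. Let $A_N(s,t)$ be the L\'evy area. The variables $f(P_x(m))\wedge f(P_x(n))$, $m<n$, are orthogonal. So areas over disjoint intervals are orthogonal, and
\[
\E|X_N(t)-X_N(s)|^4+\E|A_N(s,t)|^2\ll|t-s|^2 .
\]
By Chen's relation, $A_N(0,t)$ differs from the area of an inscribed polygon of mesh $h$ by $O(h^{1/2})$ in $L^2$. Together with Theorem \ref{thm:main}, this identifies the finite dimensional limits.

Kolmogorov's criterion gives uniform tightness. For $2<p'<p$, the dyadic bound for variation norms \cite[Section 4.1]{LQ} gives
\[
\E\|\mathbf X_N\|_{p'\text{-var}}^{p'}\ll\sum_{l\ge1}l^{p'}2^{l(1-p'/2)}<\infty .
\]
Interpolation \cite[Chapter 8]{FV} gives tightness in $p$-variation.
\end{proof}

By continuity of the solution map \cite{FV}, differential equations with $C_b^3$ coefficients driven by these sums converge to Stratonovich equations. This contrasts with degree two, where the limit is not a semimartingale \cite{CS}.

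\begin{remark}
In degree two, the family $(\,\cdot-t)^2$ has positive weight, and Section \ref{sec:families} cannot exclude quadratic drift. The opposite horocycle flow on the space underlying the theta process produces such a drift.
\end{remark}

\begin{remark}
We do not prove Poisson statistics for bounded $N\delta_N$. The limiting fields then have jumps, and the concentration used in Section \ref{sec:lower} can fail. The proof also needs at least three random nonconstant coefficients, so it does not treat $\alpha n^d$. It gives no rate of convergence.
\end{remark}

\appendix
\section{Separated Sets of Linear Forms}
Let $\fa$ be a finite-dimensional real vector space. Let $\sigma$ be a compactly supported probability measure on $[0,1]\times\fa^*$ with bounded density. Suppose that the functionals in its support span $\fa^*$. Say that $f\in\fa[t]$ has order at least $o$ if $(t-u)^o$ divides $\xi(f(t))$ for all $(u,\xi)$ in the support. As before, $\|a\|_A=\sup_A|\xi(a)|$.

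\begin{lemma}\label{lem:sep}
Let $f_1,\dots,f_n$ be independent over $\R(t)$, of orders at least $o_1\ge\dots\ge o_n\ge1$. There are $\theta,c>0$ and $k$ such that, for all large $K$, the support has a finite nested sequence of finite partitions with the following properties.
\begin{enumerate}
\item[(a)] Each cell of the finest partition lies over one interval of a grid of mesh comparable to $K^{-1+\theta}$. At most $K^{\theta/3}$ cells lie over each interval.
\item[(b)] If $\sigma(\cG)\ge1-c$, there are $k$ points of $\cG$ and a set $\cF\subset\fa$ with at least $K^{\sum o_i-1/4}$ elements, as follows. For each nonzero difference $a$ of elements of $\cF$, some cell $A$ containing one of the points satisfies
\[
\|a\|_A\le\tfrac12,\qquad\int_A\xi(a)^2\,d\sigma\ge c\,\sigma(A)>0 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We choose, in this order, a large integer $1/\theta$, a large exponent $A_0$, a large integer $b$, and a small $\eta>0$. Put $\kappa=\theta^3/10$. Let $S$ be the largest multiple of $\theta^{-2}$ with $b^S\le K^{1-\theta}$.

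\emph{Step 1: the partitions.} By compactness, there is $c_0\in(0,\frac12]$ such that every $a\ne0$ has $|\xi(a)|>c_0\|a\|_{\operatorname{supp}\sigma}$ on a set of measure at least $c_0$. Call a set $A$ \emph{balanced} if
\[
\sigma\big(A\cap\{|\xi(a)|>\eta\|a\|_A\}\big)\ge c_0\,\sigma(A)\qquad\text{whenever }0<|a|\le K^{A_0}\|a\|_A .
\]
The support is balanced, and it is the only cell of level $0$. To pass to level $s\le S$, cut each cell along the intervals of length $b^{-s}$. Then, as long as a cell is unbalanced, choose a witness $a$ and split the cell into its \emph{bulk} $\{|\xi(a)|\le\eta\|a\|_A\}$ and the rest. Allow each point at most $\kappa\log_2K$ splits in total. At most $K^\kappa$ cells then lie over each interval, which gives (a).

The volume of $\{a:\|a\|_A\le1,\ |a|\le K^{A_0+1}\}$ never decreases as $A$ shrinks. It grows by a factor $\gg1/\eta$ on passing to a bulk. At each split, a random point enters the bulk with probability at least $\frac12$. So the expected number of splits is $O(A_0\log K/\log(1/\eta))$. For small $\eta$, the points that exhaust their allowance have measure as small as we wish.

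The points lying in a cell of some level $s$ with measure below $b^{-s}K^{-2\kappa}$ have total measure $o(1)$. Remove both exceptional sets from $\cG$. Every cell that meets $\cG$ is now balanced and has measure at least $b^{-s}K^{-2\kappa}$.

Divide the levels into $1/\theta$ \emph{stages} of $\theta S$ levels each. Define $\gamma_{1/\theta}=c_0/4$ and $\gamma_i=\gamma_{i+1}^2$. Call a cell $A$ of level $i\theta S$ \emph{good} if $\sigma(A\setminus\cG)\le\gamma_i\sigma(A)$. For small $c$ and $\eta$, the support is good.

\emph{Step 2: one level.} A \emph{list} $\mathbf f=(f_1,\dots,f_r)$ consists of polynomials of bounded degree and with bounded coefficients, of orders at least $o_1\ge\dots\ge o_r\ge1$. Put $o(\mathbf f)=\sum o_l$ and
\[
\Delta_A(\mathbf f)=\sup_{(u_i,\xi_i)\in A}\ \sup_{0\le t\le1}\big|\det\big(\xi_i(f_l(t))\big)_{i,l\le r}\big| .
\]
By Laplace expansion, $\Delta_A(\mathbf f)\ll\Delta_A(\mathbf f')$ for every sublist $\mathbf f'$.

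Let $A$ be a cell of level $s$ over an interval $I$, with $\Delta_A(\mathbf f)>0$. We choose functionals $\xi_1^*,\dots,\xi_r^*$ from $A$ by Gaussian elimination. Given the first $l-1$, define $g_l\in\fa[t]$ by letting $\xi(g_l)$ be the determinant of $\xi_1^*,\dots,\xi_{l-1}^*,\xi$ against $f_1,\dots,f_l$. Choose $\xi_l^*$ so that $\delta_l=\xi_l^*(g_l)$ satisfies
\[
m_l:=\sup_I|\delta_l|\ge\tfrac12\sup_{t\in I}\|g_l(t)\|_A .
\]
Then $g_l$ has order at least $o_l$. It equals $\delta_{l-1}f_l$ plus a combination of earlier terms, where $\delta_0=1$. Compare the determinants formed with $g_1,\dots,g_l$ and with $f_1,\dots,f_l$, and recall that sup norms of polynomials are multiplicative up to constants. This gives
\begin{equation}\label{eq:pivot}
m_l\ge K^{-O(1)}\Delta_A(\mathbf f).
\end{equation}

Call an interval of level $s+1$ \emph{exceptional} for $(A,\mathbf f)$ if it is within $b^{-s-\theta}$ of a complex root of some $\delta_l$. There are $O(b^{1-\theta})$ such intervals. Let $u_0\in I$ lie in none of them, and put $a_l=g_l(u_0)/m_l$.

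The matrix $(\xi_i^*(a_l))$ is triangular. Its entries are at most $2$ in modulus, and its diagonal entries are at least $b^{-O(\theta)}$. Hence
\[
\Big\|\sum n_la_l\Big\|_A\ge b^{-O(\theta)}\max|n_l| .
\]
Also $\|a_l\|_A\le2$. By Markov's inequality for polynomials, $|\xi(a_l)|\ll(b^s|u-u_0|)^{o_l}$ on $A$.

Let $\varrho=b^{-o}/(16n)$, where $o$ is the total order of the original list. For a large constant $C_1$ independent of $\theta$, put
\[
\cF_s=\Big\{\varrho\sum_ln_la_l:\ n_l\in b^{C_1\theta}\Z\cap[0,b^{o_l}]\Big\}.
\]
This set has at least $b^{o(\mathbf f)-O(\theta)}$ elements. Each nonzero difference $a$ satisfies
\begin{equation}\label{eq:block}
\varrho b^\theta\le\|a\|_A\le\tfrac18,\qquad\|a\|_{A'}\ll\varrho\,b^{s+1-s'},
\end{equation}
for every cell $A'\subset A$ of level $s'>s$ whose interval contains $u_0$.

\emph{Step 3: recursion over the stages.} Call a finite set \emph{separated in $A$} if there are boundedly many points of $\cG\cap A$ with the following property. For each nonzero difference $a$, some cell $A^*\subset A$ containing one of the points has
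\[
\varrho-o(1)\le\|a\|_{A^*}\le\tfrac14+o(1).
\]
Here $o(1)$ refers to $K\to\infty$. We use the following rule.
\begin{itemize}
\item[$(*)$] Suppose that $\cF'$ is separated in $A'\subset A$, and that $\cF''$ is separated in $A$ and has $\|\cdot\|_{A'}=o(1)$. Then $\cF'+\cF''$ is separated in $A$ and has $|\cF'||\cF''|$ elements.
\end{itemize}
Let $A$ be a good cell of level $s=i\theta S$, and let $\Delta_A(\mathbf f)\ge K^{-\lambda}$. We construct a set separated in $A$, by induction on the length of $\mathbf f$ and then on the number of remaining stages. Its elements will be combinations of vectors $f_l(t)$, $0\le t\le1$, with coefficients of total size at most $K^{\lambda^*}$. The exponent $\lambda^*$ will depend only on $\lambda$, $\theta$, and the length and degrees of $\mathbf f$. So $A_0$ can be fixed in advance, larger than all the exponents that arise. If $s=S$, take $\{0\}$.

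If $s<S$, we claim that there is $(u_0,\xi_0)\in\cG\cap A$ such that:
\begin{enumerate}
\item[(i)] $\sup_t|\xi_0(f_1(t))|\ge K^{-\lambda-1}$;
\item[(ii)] its cell $A'$ of level $s+\theta S$ is good;
\item[(iii)] it enters an exceptional interval at no more than $\theta^2S$ levels of this stage.
\end{enumerate}
Since $A$ is balanced, (i) holds on a proportion at least $c_0$ of $A$. Membership of $\cG$ or (ii) fails on a proportion at most $c_0/2$. A cell is determined by its interval and by the outcomes of the splits. So the points violating (iii) have measure
\[
\ll b^{-s}K^\kappa C^Sb^{-\theta^3S}\le b^{-s}K^{\kappa-\theta^3/2}
\]
when $b$ is large. This is $o(\sigma(A))$, and the claim follows.

From a predetermined, rapidly increasing sequence, choose consecutive terms $\lambda''>\lambda'\ge\lambda+1$ such that no sublist has $\Delta_{A'}\in[K^{-\lambda''},K^{-\lambda'})$. Go through $f_1,\dots,f_r$ in order. \emph{Keep} $f_l$ if, together with the terms already kept, it has $\Delta_{A'}\ge K^{-\lambda'}$. By (i), $f_1$ is kept.

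Suppose that all terms are kept. Apply Step 2 to the cells containing $(u_0,\xi_0)$ at the nonexceptional levels of the stage, omitting the last $\theta^2S$ levels. Let $\cF''$ be the sum of the resulting sets. Its coefficients are polynomially bounded, by \eqref{eq:pivot}. To separate two of its elements, use the last level at which their summands differ. By \eqref{eq:block}, the earlier levels contribute $O(\varrho)$ there. So $\cF''$ is separated in $A$, and it is $o(1)$ on $A'$. Combine it by $(*)$ with the set constructed for $(A',\mathbf f)$.

Suppose instead that some terms are rejected. For each rejected $f_l$, choose points of $A'$ that realize, within a factor $2$, the value $\Delta_{A'}$ of the previously kept terms. Form the bordered determinant $g_l$ from these points, as in Step 2. It has order at least $o_l$, and $\|g_l(t)\|_{A'}\le K^{-\lambda''}$ on $[0,1]$.

Replacing $f_l$ by $g_l$ is a triangular operation. So the list $\mathbf g$ of these polynomials has $\Delta_A(\mathbf g)\gg K^{-\lambda-n\lambda'}$. It is shorter than $\mathbf f$, so induction gives a set $\cF''$ for $(A,\mathbf g)$. If $\lambda''$ is large enough in terms of $\lambda'$, this set is $o(1)$ on $A'$. Combine it by $(*)$ with the set constructed for $A'$ and the kept list.

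\emph{Step 4: counting.} Start with the support and the original list, for which $\Delta\gg1$. A list is divided fewer than $n$ times. So all degrees stay bounded independently of $\theta$, and boundedly many points are used.

A division preserves the total order and forfeits at most one stage. Every other stage contributes $o(\mathbf f)\theta S-O(\theta^2S)$ to $\log_b|\cF|$. Hence $\log_b|\cF|\ge(\sum o_i-O(\theta))S$, which suffices for small $\theta$.

Finally, the separating cells are balanced, and all elements have norm at most $K^{A_0-1}$. So $\int_{A^*}\xi(a)^2\,d\sigma\ge\frac14c_0\eta^2\varrho^2\sigma(A^*)$.
\end{proof}

\end{document}
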